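\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\GG}{{\bf G}}
\newcommand{\g}{\mf{g}}
\newcommand{\q}{\mf{q}}
\newcommand{\OO}{\mc{O}}
\newcommand{\GF}{\mc{G}_F}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

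\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
A $p$-adic Galois representation of a number field may ramify at
infinitely many primes.  We show that if its image contains an open
subgroup of $\SL_r$, then it is a limit of finitely ramified
representations with the same image.  This follows from a local-global
principle: up to the loss of a bounded number of digits, a
representation modulo $p^n$ with large image that lifts locally has a
finitely ramified lift with the same coefficients.  Nothing is assumed
about $p$, the residual representation, or complex conjugation.  As an
application, we determine for every $p$, including $p = 2$, which
uniform open subgroups of a split simple $p$-adic group are Galois
groups of finitely ramified extensions of $\Q$ disjoint from the
cyclotomic $\zp$-extension.
\end{abstract}

\title[Approximation of Galois representations]{On the approximation of
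Galois representations\\ by finitely ramified ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a prime $p$ and a finite extension $k$ of $\qp$, with ring of
integers $\OO$.  Let $F$ be a number field with absolute Galois group
$\GF$.  All homomorphisms and cocycles will be continuous, and we call
a homomorphism on $\GF$ {\em finitely ramified} if it is unramified at
almost all places.  Characters and representations arising from
geometry have this property, but R.\ Ramakrishna \cite{R3} constructed
surjections $\mc{G}_{\Q} \to \GL_2(\zp)$ that do not.  Limits of
Galois representations were then studied by C.\ Khare \cite{Kh} and in
\cite{BCKL}, and one is led to the following problem.

\begin{question} \label{limit}
    Is every representation $\GF \to \GL_r(k)$ with large image a
    limit of finitely ramified representations $\GF \to \GL_r(k)$?
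\end{question}

This is a question about lifting representations modulo $p^n$ without
enlarging $k$, for which the basic tool is the method of auxiliary
primes of \cite{R2}.  For two-dimensional representations of
$\mc{G}_{\Q}$ with $p \ge 5$ and large residual image, results of this
kind are found in \cite{Kh} and \cite{KR}.  The most general lifting
theorems known to us are those of N.\ Fakhruddin, Khare, and S.\
Patrikis \cite{FKP1, FKP2}.  They apply to reductive groups, but they
take $p$ to be large and place conditions on the residual
representation.  We shall see that neither restriction is needed.

\begin{theorem} \label{approx}
    Let $r \ge 2$, and let $\rho \colon \GF \to \GL_r(k)$ be a
    representation whose image contains an open subgroup of
    $\SL_r(k)$.  Then $\rho$ is the limit, uniformly on $\GF$, of
    finitely ramified representations having the same determinant and
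    the same image as $\rho$.
\end{theorem}

To state the underlying lifting theorem, let $\GG$ be a split,
connected, almost simple group over $k$, with Lie algebra $\g$ of
dimension $d$.  Let $G$ be any compact open subgroup of $\GG(k)$.  Fix
a $G$-stable $\OO$-lattice $\Lambda \subset \g$, so small that
$[\Lambda,\Lambda] \subset p^2\Lambda$ and the exponential maps
$\Lambda$ bijectively onto an open subgroup of $G$.  Set
$G_n = \exp(p^n\Lambda)$, and let $D_v$ denote a decomposition group
at a place $v$ of $F$.

\begin{theorem} \label{main}
    There is a constant $c = c(F,G,\Lambda)$ with the following
    property.  Let $n \ge c$, and let
    $\bar{\rho} \colon \GF \to G/G_n$ be a surjection whose
    restriction to each $D_v$ lifts to $G$.  Unless $\GG = \SL_r$,
    assume that the lifts at $v \mid p$ can be chosen with
    $H^2(D_v,\g) = 0$.  Then the reduction of $\bar{\rho}$ modulo
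    $G_{n-c}$ lifts to a finitely ramified surjection $\GF \to G$.
\end{theorem}

Since $G$ may be a pro-$p$ group, Theorem \ref{main} has consequences
for the inverse Galois problem.  R.\ Greenberg \cite{Gr} began the
construction of finitely ramified representations
$\mc{G}_{\Q} \to \GL_r(\zp)$ with open image, and C.\ Maire \cite{Ma}
obtained them for all $r$.  For odd $p$, D.\ Lim and Maire \cite{LM}
recently realized every nonscalar class of complex conjugation.  Their
method leaves out the even case, in which complex conjugation is
scalar.  There one has Ramakrishna's $\SL_2(\Z_3)$-extension of $\Q$
\cite{R1} and, for large $p$, what can be drawn from the lifting
theorems above.  In another direction, F.\ Hajir, M.\ Larsen, Maire,
and Ramakrishna \cite{HLMR} realized the congruence subgroups of
$\SL_r(\zp)$ over $\Q$ for odd $p$, using infinitely many ramified
primes.  Let $\Q_{\infty}$ be the cyclotomic $\zp$-extension of $\Q$.

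\begin{theorem} \label{real}
    For a uniform open subgroup $G$ of $\GG(k)$, the following are
    equivalent:
    \begin{enumerate}
    \item[(i)] $G \cong \Gal(L/\Q)$ for some $L$ with
    $L \cap \Q_{\infty} = \Q$;
    \item[(ii)] there is such an $L$ that is finitely ramified over
    $\Q$;
    \item[(iii)] the $\zp$-lattice $\log G \subset \g$ is spanned by
    nilpotent elements.
    \end{enumerate}
    If they hold, then every number field has a finitely ramified
    Galois extension with group $G$.
\end{theorem}

These fields $L$ are totally real, as $G$ is torsion-free.  In
particular, even, finitely ramified representations
$\mc{G}_{\Q} \to \GL_r(\zp)$ with open image exist for all $p$ and $r$
(Example \ref{even}).

Several ideas in the proof of Theorem \ref{main} are borrowed.  Our
auxiliary primes are modeled on those of \cite{R2}.  The use of primes
that correct one another's Frobenius elements is the doubling method of
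\cite{KLR}.  The plan of first lifting very far, and then treating
Selmer groups modulo a fixed power of $p$ by means of Lazard's
vanishing theorem, is that of \cite{FKP1}.  In our generality, the
fields that govern these arguments are disjoint only up to a bounded
power of $p$, while the local equations must be solved exactly.  We
overcome this by taking Frobenius elements that are products of high
$p$-power powers, by letting them miss the local condition by a
prescribed amount, and by using many primes in place of two.

The paper is arranged as follows.  Section \ref{local} treats local
conditions, and Section \ref{aux} contains two constructions of
auxiliary primes (Propositions \ref{double} and \ref{kill}).  In
Section \ref{lifts}, we prove a version of Theorem \ref{main} with
arbitrary local conditions (Theorem \ref{general}) and deduce Theorem
\ref{approx}.  Theorem \ref{real} is proven in Section \ref{totreal},
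and Section \ref{examples} gives some examples.

\section{Local conditions} \label{local}

We keep the notation $\GG$, $G$, and $\Lambda$ of the introduction.
For $n \ge M \ge 1$, the group $G_M$ acts trivially on
$\Lambda/p^M\Lambda$, and $x \mapsto \exp(p^nx)$ induces a
$G$-equivariant isomorphism
\begin{equation} \label{graded}
    \Lambda/p^M\Lambda \cong G_n/G_{n+M}.
\end{equation}
The Frattini subgroup $G_1$ of $G_0$ lies in that of $G$, so the
surjectivity of a homomorphism to $G$ or $G/G_n$ can be tested modulo
$G_1$.

Manifolds will be $k$-analytic and of pure dimension.  We identify the
tangent spaces of $G^j$ with $\g^j$ by right translation.

\begin{lemma} \label{tangent}
    Let $Z \subset G^j$ be a compact submanifold, and let
    $a \colon Z \to k$ be either constant or a submersion.  For
    $z \in Z$, let $T_z$ be the intersection of $\Lambda^j$ with the
    tangent space at $z$ to the fiber of $a$.  Given $M$, the
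    following hold for all sufficiently large $m$ and all $z \in Z$.
    \begin{enumerate}
    \item[(a)] If $z' \in Z$ and $z' \equiv z \bmod G_m$, then
    $T_{z'}$ and $T_z$ have the same image in
    $(\Lambda/p^M\Lambda)^j$.
    \item[(b)] For each $t \in T_z$, the fiber through $z$ contains a
    point congruent to $\exp(p^mt)z$ modulo $G_{m+M}$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    The tangent spaces vary continuously in the Grassmannian, and (a)
    follows by compactness.  Cover $Z$ by finitely many polydisc
    charts on which $a$ is constant or a coordinate.  For large $m$,
    translating $z$ in its chart by the vector corresponding to $p^mt$
    gives a point of the same chart and fiber.  By Taylor's formula,
    this point is congruent to $\exp(p^mt)z$ modulo $G_{2m-C}$, with
    $C$ independent of $z$, $t$, and $m$.
\end{proof}

The group $D_v$ is topologically finitely generated.  By a {\em local
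condition} at $v$, we mean a subset $Z_v$ of $\Hom(D_v,G)$ that is
stable under conjugation by $G$ and becomes a compact submanifold of
$G^j$ upon evaluation at some set of $j$ generators.  We apply Lemma
\ref{tangent} to $Z_v$ with $a$ constant.  Two homomorphisms that agree
modulo $G_m$ differ modulo $G_{m+M}$ by a cocycle, so part (b), for all
$M$, identifies $T_z$ with a submodule of $Z^1(D_v,\Lambda)$.  It is
saturated and contains the coboundaries.  Hence $T_z/p^MT_z$ is a free
$\OO/p^M\OO$-submodule of $Z^1(D_v,\Lambda/p^M\Lambda)$ of rank
$\dim Z_v$ that contains the coboundaries.

\begin{lemma} \label{exist}
    A homomorphism $z \colon D_v \to G$ lies in a local condition of
    dimension
    \begin{enumerate}
    \item[(a)] $d - \dim \g^{D_v}$, if $v$ is archimedean;
    \item[(b)] $d$, if $v$ is finite and prime to $p$;
    \item[(c)] $d + d[F_v:\qp]$, if $v \mid p$ and $H^2(D_v,\g) = 0$.
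    \end{enumerate}
\end{lemma}

\begin{proof}
    In (a), take the conjugacy class of $z$.  In (b), take the set
    $Z_v$ of homomorphisms whose restriction to the inertia group
    $I_v$ is $G$-conjugate to that of $z$.  Let $C$ be the centralizer
    of $z(I_v)$ in $G$.  Generate $D_v = I_v \rtimes \hat{\Z}$ by a
    Frobenius element $\sigma$ and finitely many $g_i \in I_v$, enough
    that the $z(g_i)$ have the same centralizer in $\GG$ as $z(I_v)$.
    The extensions of $z|_{I_v}$ to $D_v$ correspond to the values in
    $z(\sigma)C$ at $\sigma$.  So $Z_v$ is an analytic fiber bundle
    with fiber $C$ over the orbit $G/C$ of $(z(g_i))_i$.

    For (c), embed $\GG$ in some $\GL_r$ so that
    $G \subset \GL_r(\OO)$.  The universal lifting ring presents
    $\Hom(D_v,G)$ near $z$ as an analytic subspace of $G^j$, and the
    completed local ring of this space at $z$ prorepresents the lifts
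    of $z$ to points of $\GG$ over Artinian local $k$-algebras (cf.\
    \cite[\S 2.3]{Ki}).  As $H^2(D_v,\g) = 0$, the space is smooth at
    $z$, of dimension $\dim Z^1(D_v,\g) = d + d[F_v:\qp]$.  Take the
    union of the conjugates of a small compact open neighborhood of
    $z$.
\end{proof}

For general linear groups, the hypothesis in (c) can be arranged by a
small perturbation.

\begin{lemma} \label{dense}
    For $v \mid p$, every $z \colon D_v \to \GL_r(k)$ is a uniform
    limit of representations $D_v \to \GL_r(k)$ with
    $H^2(D_v,\mf{gl}_r) = 0$.
\end{lemma}

\begin{proof}
    We use induction on $r$.  Let $W$ be the space of $z$.  By local
    duality, we may suppose that there is a nonzero $D_v$-map
    $W \to W(1)$.  Then $W$ has a simple submodule $V$ such that
    $V(1)$ is a constituent of $W$.  Let $W_1$ be the largest
    submodule of $W$ whose constituents are all among the $V(-i)$ with
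    $i \ge 0$, and set $W_2 = W/W_1$.  Both are nonzero.  By
    maximality, $\Hom_{D_v}(W_1(-1),W_2) = 0$, and therefore
    $H^2(D_v,\Hom(W_2,W_1)) = 0$.

    Let $B \subset \Hom(W_2,W_1)$ be a stable lattice containing the
    values of a cocycle $f$ that defines $W$, and let $p^i$ kill
    $H^2(D_v,B)$.  Let $n > i$.  If $W_1'$ and $W_2'$ are close enough
    to $W_1$ and $W_2$, then the new action on the lattice gives a
    module $B'$ with $B'/p^n = B/p^n$.  As $H^2(D_v,-)$ is right
    exact, $p^i$ kills $H^2(D_v,B')$ too, so $f \bmod p^{n-i}$ lifts
    to $Z^1(D_v,B')$.  Thus some extension $W'$ of $W_2'$ by $W_1'$ is
    close to $W$.

    By induction, we may take $\Hom_{D_v}(W_l',W_l'(1)) = 0$ for
    $l = 1,2$.  After twisting $W_1'$ by an unramified character near
    $1$, it also has no constituent in common with $W_2'(\pm 1)$.
    Then $\Hom_{D_v}(W',W'(1)) = 0$, as required.
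\end{proof}

\section{Auxiliary primes} \label{aux}

In this section, $\rho \colon \GF \to G/G_n$ is a surjection and
$1 \le M \le n$.  It will be essential that our constants do not
depend on $\rho$, $n$, or $M$.  Let $\kappa$ be the $p$-adic
cyclotomic character, and let $K$ be the field cut out by $\rho$ and
$\kappa$.  We fix a generator of $\zp(1)$ and set
$$
    R = \OO/p^M\OO, \qquad A = \Lambda/p^M\Lambda, \qquad
    A^* = \Hom_R(A,R)(1).
$$

Let us recall what we need of duality \cite[Chapters VII and
VIII]{NSW}, with the local pairings $\langle\ ,\ \rangle_v$ taken to
have values in $R$.  For $q \nmid p$, let $\sigma_q \in D_q$ be a
Frobenius element, and let $\tau_q$ be a generator of tame inertia
that maps to our generator of $\zp(1)$.  If $A$ is unramified at $q$,
then with a suitable global choice of sign,
\begin{equation} \label{pairing}
    \langle f,\psi \rangle_q =
    \begin{cases}
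    \psi(\sigma_q)(f(\tau_q)) & \text{if $\psi$ is unramified,} \\
    \pm\psi(\tau_q)(f(\sigma_q)) & \text{if $f$ is unramified.}
    \end{cases}
\end{equation}
Submodules $\mc{L}_v \subset H^1(D_v,A)$, almost all equal to the
unramified classes, define a Selmer group $\Sel \subset H^1(F,A)$ and
a dual Selmer group $\Sel^* \subset H^1(F,A^*)$.  The Poitou--Tate
sequence
\begin{equation} \label{pt}
    H^1(F,A) \to \bigoplus_v H^1(D_v,A)/\mc{L}_v \to \Hom_R(\Sel^*,R)
\end{equation}
is exact, as it is with $A$ and $A^*$ interchanged, and one has the
Greenberg--Wiles formula
\begin{equation} \label{gw}
    \frac{|\Sel|}{|\Sel^*|} = \frac{|H^0(F,A)|}{|H^0(F,A^*)|}
    \prod_v \frac{|\mc{L}_v|}{|H^0(D_v,A)|}.
\end{equation}
The groups $\Sha^2(F,A)$ and $\Sha^1(F,A^*)$ of everywhere locally
trivial classes are dual.

Fix a split maximal torus of $\GG$, with Lie algebra $\mf{t}$, and a
system of positive roots.  Let $X$ generate the intersection of
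$\Lambda$ with the highest root space.  Let $\xi \colon \g \to k$ be
the linear form that vanishes on all root spaces and is a multiple of
the highest root on $\mf{t}$, scaled so that $\xi(\Lambda) = \OO$.

The closed commutator subgroup $U$ of $G$ is open.  Let $\Gamma$ be
the inverse image in $G \times \zp^{\times}$ of $(\rho,\kappa)(\GF)$.
Since $\Gamma$ surjects onto $G$, it contains $U \times 1$, and hence
also $(1,\kappa(g)^{[G:U]})$ for all $g \in \GF$.  Thus
\begin{equation} \label{gamma}
    \Gamma \supset U \times (1+p^{e_0}\zp)
\end{equation}
for some $e_0 \ge 2$ that depends only on $F$ and $G$.

\begin{lemma} \label{const}
    The following hold for all $e$ exceeding a bound that depends only
    on $F$, $G$, and $\Lambda$.
    \begin{enumerate}
    \item[(a)] We have $|H^0(F,A^*)| \le p^e$ and
    $p^e\Sha^2(F,A) = 0$.
    \item[(b)] If $f \in H^1(F,A)$ and $\xi(f(g)) = 0$ for all
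    $g \in \mc{G}_K$, then $p^ef = 0$.  If $\psi \in H^1(F,A^*)$ and
    $\psi(g)(X) = 0$ for all $g \in \mc{G}_K$, then $p^e\psi = 0$.
    \item[(c)] If $H$ is a finite $R$-submodule of $H^1(F,A^*)$, then
    each element of $p^e\Hom_R(H,R)$ has the form
    $\psi \mapsto \psi(g)(X)$ with $g \in \mc{G}_K$.
    \item[(d)] The $\Z[\GF]$-submodule of $A \oplus A^*$ generated by
    $(X,\xi)$ contains $p^e(A \oplus A^*)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    By \eqref{gamma}, there are finitely many possibilities for
    $\Gamma$.  Lazard's comparison with Lie algebra cohomology
    \cite[V.2.4.10]{La} and Whitehead's vanishing theorem show that
    $\g$ and its twisted dual have trivial $\Gamma$-cohomology.  Their
    lattices therefore have finite cohomology.  So, for large
    $i \ge e_0$, the groups $H^0$ and $H^1$ of $\Gamma$ with values in
    $A$ or $A^*$ have order at most $p^i$, for every $M$.  In
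    particular, $p^i$ kills each class in $H^1(F,A)$ or $H^1(F,A^*)$
    that vanishes on $\mc{G}_K$.  This applies to $\Sha^1(F,A^*)$ by
    the \v{C}ebotarev density theorem, which proves (a).

    The $\qp$-span of $\Ad(U)$ is an algebra containing the $k$-space
    $\ad(\g)$, so it is $\End_k(\g)$ by Burnside's theorem.
    Increasing $i$, we may assume that the image of $\zp[U]$ contains
    $p^i\End_{\OO}(\Lambda)$.  A $U$-stable subgroup of $A$ killed by
    $\xi$, or of $A^*$ killed by evaluation at $X$, is then killed by
    $p^i$.  This gives (b) for $e \ge 2i$.

    The functionals in (c) form a subgroup $Y$ of $\Hom_R(H,R)$.
    Replacing $g$ by a product of its conjugates, we see that
    $p^i\OO Y \subset Y$.  The annihilator of $\OO Y$ in $H$ is killed
    by $p^{2i}$, so $Y \supset p^{3i}\Hom_R(H,R)$.  Finally, the
    element $(1,1+p^i)$ of $\Gamma$ shows that the submodule in (d)
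    contains $(0,p^i\xi)$ and $(p^iX,0)$, and we apply $\zp[U]$ to
    these.
\end{proof}

We fix such an $e \ge 1$, large enough that $\xi(Y_0) = p^e$ for some
$Y_0 \in \mf{t} \cap \Lambda$.  Evaluating the sum of the positive
coroots at an element $y \neq 1$ of $\zp^{\times}$ near $1$, we obtain
$s_1 \in U$ with $\Ad(s_1)X = u_1X$ and $u_1 \in 1+p^{e_0}\zp$.  Set
$$
    s = s_1^{p^{2e}}, \qquad u = u_1^{p^{2e}}, \qquad Y = p^{2e}Y_0.
$$
Then $u$ is a simple eigenvalue of $\Ad(s)$.  For $\sigma$ in a small
compact open conjugation-stable neighborhood $\Omega \subset G$ of
$s$, the operator $\Ad(\sigma)$ has a unique eigenvalue $a(\sigma)$
near $u$.  The differential of $a$ at $s$ is a nonzero multiple of
$\xi$, so we may assume that $a$ is a submersion on $\Omega$, and
hence on the compact $(d+1)$-dimensional manifold
$$
    \mc{Z} = \{ (\sigma,\exp x) \mid \sigma \in \Omega,\
    x \in \Lambda,\ \Ad(\sigma)x = a(\sigma)x \}.
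$$
For a prime $q \nmid p$ with norm $Nq$ near $u$, we view the fiber
$Z_q \subset \mc{Z}$ over $Nq$ as the set of values at
$(\sigma_q,\tau_q)$ of tame homomorphisms $D_q \to G$.  It is a local
condition of dimension $d$.  It contains points as close to $(s,1)$ as
we wish once $Nq$ is close enough to $u$, and
$$
    T_{(s,1)} = (\Lambda \cap \ker \xi) \oplus \OO X.
$$

Our first construction will allow us to keep a representation fixed,
up to conjugacy, at any finite set of places while lifting it.

\begin{proposition} \label{double}
    Suppose that $n = m+M$, with $m \ge M$ and $G_m \subset U$.  Let
    $N \ge M$, and let $S$ be a finite set containing the places above
    $p$ and $\infty$ and those at which $\rho$ ramifies.  Given
    $\alpha_v \in H^1(D_v,A)$ for $v \in S$, there are a finite set
    $Q$ of primes outside $S$ and a cocycle $h \in Z^1(\GF,A)$,
    unramified outside $S \cup Q$, such that $h$ has class
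    $p^{6e}\alpha_v$ at each $v \in S$ and
    $$
        Nq \equiv u \bmod p^N, \qquad \rho(\sigma_q) = \exp(p^mY)s,
    $$
    $$
        h(\tau_q) \in RX, \qquad \xi(h(\sigma_q)+Y) = 0
    $$
    for each $q \in Q$ and a suitable choice of $D_q$.
\end{proposition}

\begin{proof}
    The classes in $H^1(F,A)$ that are trivial on $S$ and unramified
    elsewhere form a finite group, which shrinks as $S$ grows.
    Enlarging $S$, with $\alpha_v = 0$ at the new places, we may
    assume that this group is $\Sha^1(F,A)$.  Let
    $H \subset H^1(F,A^*)$ consist of the classes unramified outside
    $S$.

    We begin by selecting a Frobenius class.  By \eqref{gamma}, there
    is $\sigma_1 \in \GF$ with $\rho(\sigma_1) = \exp(p^mY_0)s_1$ and
    $\kappa(\sigma_1) = u_1$.  It fixes the form $\xi$ on $A$ and the
    form on $A^*$ given by evaluation at $X$.  By Lemma
    \ref{const}(c), there is $g \in \mc{G}_K$ with
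    $$
        \psi(g)(X) = -p^e\Bigl(\psi(\sigma_1)(X) +
        \sum_{v \in S} \langle \alpha_v,\psi \rangle_v\Bigr)
    $$
    for all $\psi \in H$.  Set $\sigma_0 = g^{p^e}\sigma_1^{p^{2e}}$.
    Then $\rho(\sigma_0) = \exp(p^mY)s$ and $\kappa(\sigma_0) = u$,
    and
    \begin{equation} \label{frob}
        \psi(\sigma_0)(X) + \sum_{v \in S}
        \langle p^{2e}\alpha_v,\psi \rangle_v = 0
    \end{equation}
    for all $\psi \in H$.  Moreover, for arbitrary cocycles $f$ and
    $\eta$ on $\GF$ with values in $A$ and $A^*$, the shape of
    $\sigma_0$ gives
    \begin{equation} \label{divisible}
        \xi(f(\sigma_0)) \in p^eR, \qquad \eta(\sigma_0)(X) \in p^eR.
    \end{equation}

    Let $K_0$ be the field cut out by $\rho$ and $\mu_{p^N}$, and let
    $K_1$ be its maximal abelian extension of exponent dividing $p^M$
    that is unramified outside $S$.  Let $\mc{C}$ be the set of primes
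    $\q$ of $K_1$, not above $S$, with Frobenius element
    $\sigma_0|_{K_1}$ over $F$.  For $\q \in \mc{C}$, we write $q$ for
    the prime of $F$ below it and take $D_q$ at a place above $\q$, so
    that $\sigma_q \in \mc{G}_{K_1}\sigma_0$.  Densities in $\mc{C}$
    will be relative Dirichlet densities of the corresponding primes
    of the fixed field of $\sigma_0$ in $K_1$.

    The classes in $H$ vanish on $\mc{G}_{K_1}$.  By \eqref{pairing},
    \eqref{pt}, and \eqref{frob}, each $\q \in \mc{C}$ therefore
    admits a cocycle $h_{\q} \in Z^1(\GF,A)$, unramified outside
    $S \cup \{q\}$, with $h_{\q}(\tau_q) = X$ and with class
    $p^{2e}\alpha_v$ at every $v \in S$.  Our assumption on $S$
    likewise provides $\eta_{\q} \in Z^1(\GF,A^*)$, unramified outside
    $S \cup \{q\}$, with $\eta_{\q}(\tau_q) = \xi$.  If $q' \neq q$,
    then the reciprocity law for $h_{\q'} \cup \eta_{\q}$ reads
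    $$
        \xi(h_{\q'}(\sigma_q)) = \pm\eta_{\q}(\sigma_{q'})(X) + c_{\q},
    $$
    where the contribution $c_{\q}$ of $S$ lies in $p^{2e}R$ and does
    not depend on $\q'$.  Hence
    \begin{equation} \label{link}
        \bigl(\xi(h_{\q}(\sigma_{q'})),\ \xi(h_{\q'}(\sigma_q))\bigr)
        = \Phi_{\q}(\sigma_{q'}),
    \end{equation}
    where $\Phi_{\q} \colon \mc{G}_{K_1}\sigma_0 \to R^2$ is defined
    by
    $$
        \Phi_{\q}(\sigma) = \bigl(\xi(h_{\q}(\sigma)),\
        \pm\eta_{\q}(\sigma)(X)+c_{\q}\bigr).
    $$
    This function is invariant under conjugation by $\mc{G}_{K_1}$.

    Let $\mc{C}' \subset \mc{C}$ have positive upper density, and let
    $y \in p^eR^2$.  We claim that, for all but finitely many
    $\q \in \mc{C}$, the $\q' \in \mc{C}'$ with
    $\Phi_{\q}(\sigma_{q'}) = y$ still have positive upper density.
    To prove this, take $\q_1,\dots,\q_j$ above distinct primes of
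    $F$, and consider the homomorphism
    $$
        (h_{\q_i},\eta_{\q_i})_i \colon \mc{G}_{K_0} \to
        (A \oplus A^*)^j.
    $$
    By the definition of $K_1$, the image of $\mc{G}_{K_1}$ is
    generated by the images of the inertia groups above the $q_i$.  So
    it is the product of $j$ copies of the module in Lemma
    \ref{const}(d).  As $\Phi_{\q_i}(\sigma_0) \in p^eR^2$ by
    \eqref{divisible}, the events $\Phi_{\q_i}(\sigma) = y$ are
    independent, each of probability at least $|R|^{-2}$.  If all of
    the $\q_i$ are exceptions to the claim, then the \v{C}ebotarev
    density theorem bounds the upper density of $\mc{C}'$ by
    $(1-|R|^{-2})^j$.  This bounds $j$, as claimed.

    Now choose $\theta \in \OO$ such that
    $\xi(h_{\q}(\sigma_q)) \equiv \theta \bmod p^M$ on a subset
    $\mc{C}'$ of positive upper density.  Set $\nu = p^M$.  Given any
    $x_{il} \in p^eR$ for distinct $i,l \in \{1,\dots,\nu\}$, we can
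    find $\q_1,\dots,\q_{\nu} \in \mc{C}'$, above distinct primes of
    $F$, with $\xi(h_{\q_l}(\sigma_{q_i})) = x_{il}$.  Indeed, start
    with the set of candidates $\mc{C}'$ for every index.  By the
    claim and \eqref{link}, we can choose $\q_1$ so that, for each
    $l > 1$, the candidates giving the values $x_{l1}$ and $x_{1l}$
    have positive upper density.  Keep only these, and continue with
    $\q_2$.

    It remains to choose the $x_{il}$ and the coefficients of $h$.
    Note that $\xi(Y) = p^{3e}$.  Let $b = 1$ if $\theta \in p^e\OO$,
    and let $b = -p^{3e}/\theta$ otherwise.  In either case, $b$ is a
    divisor of $p^{3e}$ in $\OO$, and $p^{3e}+\theta b \in p^eb\OO$.
    Set $b_1 = b+p^{4e}$ and $b_i = b$ for $i > 1$.  Each $b_i/b$ is a
    unit, and $p^{3e}+\theta b_i \in p^eb\OO$.  With indices read
    modulo $\nu$, we may thus prescribe
    $$
        x_{i,i+1} = -(p^{3e}+\theta b_i)/b_{i+1}
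    $$
    and let the other $x_{il}$ be $0$.  Then $h = \sum_i b_ih_{\q_i}$
    satisfies $\xi(h(\sigma_{q_i})) = -p^{3e}$ for every $i$.  Since
    $\sum_i b_i = p^{4e}$ in $R$, its class at $v \in S$ is
    $p^{6e}\alpha_v$.
\end{proof}

The second construction bounds the exponent of a dual Selmer group.
We do not attempt to make this group vanish.

\begin{proposition} \label{kill}
    There is an $M > 7e$, depending only on $F$, $G$, and $\Lambda$,
    for which the following holds.  Let $N$ and $S$ be as in
    Proposition \ref{double}.  For $v \in S$, let
    $T_v \subset Z^1(D_v,A)$ be a free $R$-submodule of rank $d_v$
    containing the coboundaries, and assume that
    $\chi = \sum_{v \in S} (d_v-d) \ge 0$.  Then there is a finite set
    $Q$ of primes $q \notin S$ with $\rho(\sigma_q) = s$ and
    $Nq \equiv u \bmod p^N$ such that
    $$
        p^{M-e-1}\Sel^* = 0.
    $$
    Here $\mc{L}_v$ is the image of $T_v$ for $v \in S$, the image of
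    $T_{(s,1)}$ for $v \in Q$, and the group of unramified classes
    otherwise.
\end{proposition}

\begin{proof}
    At a prime $q$ as in the statement, $T_{(s,1)}/p^MT_{(s,1)}$ is a
    free module of cocycles of rank $d$ containing the coboundaries.
    Choose $Q$ with $|\Sel|$ minimal and absorb it into $S$, which
    does not change $\chi$.  Let $f \in \Sel$ and $\psi \in \Sel^*$
    have maximal orders $p^i$ and $p^j$.  We first show that
    \begin{equation} \label{exponents}
        i+j < M+2e+4.
    \end{equation}

    Suppose not.  By Lemma \ref{const}(b), the homomorphisms
    $g \mapsto p^{i-e-2}\xi(f(g))$ and
    $g \mapsto p^{j-e-2}\psi(g)(X)$ on $\mc{G}_K$ have images of order
    at least $p^2$.  Two cosets of their kernels cannot cover
    $\mc{G}_K$.  So there is $\sigma \in \GF$ above $(s,u)$ at which
    $p^{i-e-2}\xi(f(\sigma))$ and $p^{j-e-2}\psi(\sigma)(X)$ are both
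    nonzero.  Take $q \notin S$ with $\sigma_q$ close to $\sigma$.
    The ideals $I = R\,\xi(f(\sigma_q))$ and
    $J = R\,\psi(\sigma_q)(X)$ then satisfy $|I||J| > |R|$.  Let
    $\Sel'$ be the Selmer group obtained by adding $q$ to $Q$.  For
    $f' \in \Sel'$, write $f'(\tau_q) = bX$.  Reciprocity for
    $f' \cup \psi$ gives $bJ = 0$, so $b$ takes at most $|R|/|J|$
    values.  If $b = 0$, then $f' \in \Sel$ and
    $\xi(f'(\sigma_q)) = 0$.  Hence
    $|\Sel'| \le |\Sel||R|/(|I||J|) < |\Sel|$, a contradiction.

    If $i \ge 3e+4$, then \eqref{exponents} finishes the proof.  So
    assume that $p^l\Sel = 0$ for $l = 3e+3$.  Let $\mc{S}$ be the
    group of cocycles with class in $\Sel$, and use a subscript $l$
    for the objects defined by reducing $A$ and the $T_v$ modulo
    $p^l$.  Since $|\mc{L}_v|/|H^0(D_v,A)| = |R|^{d_v-d}$ for
    $v \in S$, formula \eqref{gw} becomes
    $$
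        |\Sel^*| = \frac{|\mc{S}|\,|H^0(F,A^*)|}{|A|\,|R|^{\chi}},
    $$
    and similarly modulo $p^l$.  The freeness of the $T_v$ identifies
    $\mc{S}[p^l]$ with $\mc{S}_l$, while $p^l\mc{S}$ consists of
    coboundaries.  Thus $|\mc{S}| \le |A||\mc{S}_l|$, and as
    $\chi \ge 0$, we obtain
    $$
        |\Sel^*| \le p^e|A_l||\Sel_l^*|.
    $$
    The natural map $\Sel_l^* \to \Sel^*[p^l]$ has kernel of order at
    most $p^e$, by Lemma \ref{const}(a) for $M-l$.  Therefore
    $|p^l\Sel^*| \le p^{2e}|A_l|$, and any $M > 7e$ with
    $p^{M-e-1} \ge p^{l+2e}|A_l|$ will do.
\end{proof}

\section{Finitely ramified lifts} \label{lifts}

We can now state and prove the general lifting theorem.  Note that its
constant does not depend on the local conditions.

\begin{theorem} \label{general}
    There is a constant $c = c(F,G,\Lambda)$ with the following
    property.  Let $n \ge c$, and let
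    $\bar{\rho} \colon \GF \to G/G_n$ be a surjection, unramified
    outside a finite set $S_0$ that contains the places above $p$ and
    $\infty$.  For $v \in S_0$, let $Z_v$ be a local condition
    containing a lift of $\bar{\rho}|_{D_v}$, and assume that
    $$
        \sum_{v \in S_0} (\dim Z_v - d) \ge 0.
    $$
    Then there is a finitely ramified surjection
    $\rho \colon \GF \to G$ with
    $\rho \equiv \bar{\rho} \bmod G_{n-c}$ and $\rho|_{D_v} \in Z_v$
    for all $v \in S_0$.
\end{theorem}

\begin{proof}
    Take $M$ from Proposition \ref{kill}.  Choose $m_0 \ge M$ such
    that $G_{m_0} \subset U$ and Lemma \ref{tangent} holds for
    $\mc{Z}$ and all $m \ge m_0$.  Set $c = m_0+M$.

    By a {\em solution of level} $n$, we mean a surjection
    $\rho \colon \GF \to G/G_n$, unramified outside a finite set
    $S \supset S_0$, together with lifts $z_v \in Z_v$ of
    $\rho|_{D_v}$ for $v \in S$.  For $q \in S-S_0$, the set $Z_q$ is
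    the fiber of $\mc{Z}$ defined in Section \ref{aux}.  Thus
    $\bar{\rho}$ gives a solution.

    Consider any solution of level $n \ge c$, and choose unramified
    lifts $z_v$ for $v \notin S$.  By \eqref{graded}, the obstruction
    to lifting $\rho$ to $G/G_{n+M}$ lies in $\Sha^2(F,A)$.  The
    natural map $G_n/G_{n+M} \to G_{n-e}/G_{n-e+M}$ is multiplication
    by $p^e$ on $A$.  By Lemma \ref{const}(a), there is therefore a
    lift $\rho_1 \colon \GF \to G/G_{n-e+M}$ of $\rho \bmod G_{n-e}$.
    For every $v$, we have $z_v \equiv \exp(p^{n-e}\alpha_v)\rho_1$ on
    $D_v$ for some $\alpha_v \in Z^1(D_v,A)$, and almost all
    $\alpha_v$ are unramified.  Given $0 \le j < M-e$ and
    $h \in Z^1(\GF,A)$, set $m = n-e-j$ and
    $$
        \rho' = \exp(p^mh)\rho_1 \colon \GF \to G/G_{m+M}.
    $$
    This is a surjective homomorphism congruent to $\rho$ modulo
    $G_m$.  We have $m+M > n$, and
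    \begin{equation} \label{newlocal}
        \rho'|_{D_v} \equiv \exp\bigl(p^m(h-p^j\alpha_v)\bigr)z_v
        \bmod G_{m+M}.
    \end{equation}
    We use this construction in two ways.

    First, take $j = 6e$.  Let $h$ and $Q$ be given by Proposition
    \ref{double}, applied to $\rho_1 \bmod G_{m+M}$ and the union $S'$
    of $S$ with the set of places at which $\rho_1$ ramifies.  For
    $v \in S'$, the cocycle $h-p^j\alpha_v$ is a coboundary, so
    $\rho'|_{D_v}$ lifts to a conjugate of $z_v$ by \eqref{newlocal}.
    For $q \in Q$, we have
    $$
        (\rho'(\sigma_q),\rho'(\tau_q)) \equiv \exp(p^mt)(s,1)
        \bmod G_{m+M}
    $$
    for some $t \in T_{(s,1)}$.  If $N$ was taken large enough, then
    $Z_q$ has a point congruent to $(s,1)$ modulo $G_{m+M}$, and Lemma
    \ref{tangent} shows that $\rho'|_{D_q}$ lifts to $Z_q$.  So
    $\rho'$ is a solution of higher level, with set of places
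    $S \cup Q$.

    Choose $m_1 \ge m_0$ such that Lemma \ref{tangent} holds for all
    $Z_v$ with $v \in S_0$ and all $m \ge m_1$.  After finitely many
    steps of the first kind, we have a solution of level
    $n \ge m_1+M$.  Apply Proposition \ref{kill} to it, with
    $T_v = T_{z_v}/p^MT_{z_v}$ and $N$ large.  Add the resulting
    primes $q$ to $S$, with points $z_q \in Z_q$ congruent to $(s,1)$
    modulo $G_n$.  By Lemma \ref{tangent}(a), the dual Selmer group
    attached to the $T_{z_v}$ for $v \in S$ is now killed by
    $p^{M-e-1}$.

    Second, take $j = M-e-1$.  By \eqref{pt}, there is an $h$ such
    that $h-p^j\alpha_v$ lies in $T_{z_v}/p^MT_{z_v}$ for $v \in S$
    and is unramified for $v \notin S$.  By \eqref{newlocal} and Lemma
    \ref{tangent}(b), $\rho'$ is a solution of level $n+1$ with the
    same set $S$, and its local lifts are congruent to the $z_v$
    modulo $G_{m_1}$.  Neither $A$ nor the modules
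    $T_{z_v}/p^MT_{z_v}$ have changed, so the dual Selmer group is the
    same, and this step can be repeated indefinitely.

    A step of either kind that starts at level $n$ preserves the
    reduction modulo $G_{n-M}$.  Our solutions thus converge to a
    surjection onto $G$, unramified outside $S$, with the required
    congruence.  Its restrictions lie in the $Z_v$, as these sets are
    compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
    If $\GG = \SL_r$, approximate each lift at $v \mid p$ using Lemma
    \ref{dense}.  The determinant of the approximation is close to
    $1$, so it can be removed by twisting with an $r$th root.  We may
    thus assume in all cases that $H^2(D_v,\g) = 0$ for $v \mid p$.
    For the local conditions of Lemma \ref{exist}, the sum in Theorem
    \ref{general} equals
    $d[F:\Q] - \sum_{v \mid \infty} \dim \g^{D_v}$, which is
    nonnegative.
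\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
    Let $\tilde{G} = \rho(\GF)$, and let $G$ be its image in
    $\PGL_r(k)$.  Take $\Lambda \subset \mf{sl}_r$ so small that
    $\exp(\Lambda) \subset \SL_r(k)$ lies in $\tilde{G}$ and maps
    isomorphically onto $G_0$, and identify these two groups.  For
    $n > c$, apply Theorem \ref{main} to the projectivization of
    $\rho$ modulo $G_n$, with the lifts at $v \mid p$ furnished by
    Lemma \ref{dense}.  The result is the projectivization of
    $\rho' = x\rho$ for a unique function $x \colon \GF \to G_{n-c}$.
    This $x$ is a cocycle, so $\rho'$ is a representation.  It has the
    determinant of $\rho$, and its image is $\tilde{G}$, since $G_1$
    lies in the Frattini subgroup of $\tilde{G}$.

    For almost all $v$, the restriction $\rho'|_{I_v}$ is scalar and
    Frobenius-invariant, so it has values in the finite group $\mu(k)$
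    of roots of unity in $k$.  Reducing modulo an open normal subgroup
    of $\tilde{G}$ that meets $\mu(k)$ trivially, we see that $\rho'$
    is finitely ramified.  Now let $n \to \infty$.
\end{proof}

\section{Totally real extensions} \label{totreal}

In this section, $F = \Q$ and $G$ is uniform.  Recall that $G$ is then
the lattice $\mf{L} = \log G$ with the Campbell--Hausdorff product,
that $[\mf{L},\mf{L}] \subset 2p\mf{L}$, and that
$G^{p^n} = \exp(p^n\mf{L})$ \cite[Chapter 9]{DdMS}.  Let
$X_1,\dots,X_D$ be a $\zp$-basis of $\mf{L}$.  Theorem \ref{real} rests
on the following statement about finite groups.

\begin{proposition} \label{scholz}
    Let $N \ge \max(n,3)$, and let $\Sigma$ be a finite set of primes.
    There is a surjection $\phi \colon \mc{G}_{\Q} \to G/G^{p^n}$,
    trivial on $D_p$ and $D_{\infty}$, such that each ramified prime
    $q$ has these properties: $q \notin \Sigma$,
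    $q \equiv 1 \bmod p^N$, $\phi(\tau_q)$ is conjugate to a power of
    some $\exp(X_i)$, and $\phi(\sigma_q)$ is a power of
    $\phi(\tau_q)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{real}]
    Assume (i).  An inertia group in $G$ at $q \neq p$ is generated by
    an element conjugate to its $q$th power, and the logarithm of such
    an element is nilpotent.  These logarithms span
    $\mf{L}/p\mf{L} = G/G^p$, since otherwise $L$ would contain a real
    cyclic field of degree $p$ unramified outside $p$.  This gives
    (iii).

    Assume (iii), and take the $X_i$ to be nilpotent.  By the
    Jacobson--Morozov theorem, $[H_i,X_i] = X_i$ for some
    $H_i \in \g$.  Take $n$ large, and take $N$ with
    $p^NH_i \in p^n\mf{L}$ for all $i$.  The map $\phi$ of Proposition
    \ref{scholz} lifts to $G$ locally everywhere: at a ramified prime,
    a lift is conjugate to one of the form
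    $$
        \tau_q \mapsto \exp(xX_i), \qquad
        \sigma_q \mapsto \exp(\log(q)H_i)\exp(yX_i).
    $$
    The trivial lift at $p$ has $H^2(D_p,\g) = 0$.  So Theorem
    \ref{main} yields a finitely ramified surjection
    $\mc{G}_{\Q} \to G$ that is congruent to $\phi$ modulo $G^p$.  Let
    $L$ be the field it cuts out.  Every subfield of $L$ other than
    $\Q$ contains a cyclic field of degree $p$, and that field is
    unramified at $p$ and at $\Sigma$.  Hence $L$ is linearly disjoint
    from $\Q_{\infty}$, and from any number field ramified only in
    $\Sigma$.  This proves (ii) and the last assertion, and (ii)
    implies (i).
\end{proof}

For odd $p$, the proof of Proposition \ref{scholz} is the method of
Scholz and Reichardt \cite[\S 2.1]{Se}, with inertia generators
prescribed as in \cite{HLMR}.  For $p = 2$, quadratic reciprocity
creates an obstruction.  We remove it by a form of Shafarevich's
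shrinking argument (cf.\ \cite[Chapter IX]{NSW}) that respects the
prescribed inertia.

\begin{proof}[Proof of Proposition \ref{scholz}]
    We first describe one step of the construction.  Let $P' \to P$ be
    a surjection of finite groups of exponent dividing $p^N$, whose
    kernel $C$ is central and elementary abelian with basis
    $c_1,\dots,c_l$.  Let $\mc{I}' \subset P'$ contain the $c_j$ and
    be closed under powers and conjugation, and let $\mc{I}$ be its
    image in $P$.  Call a surjection from $\mc{G}_{\Q}$ onto $P$ or
    $P'$ {\em good} if it is as in the proposition, but with the
    images of the $\tau_q$ required to lie in $\mc{I}$ or $\mc{I}'$.

    A good surjection $\phi$ onto $P$ has local lifts to $P'$ of the
    same form, unramified where $\phi$ is.  As $\Sha^2(\Q,C) = 0$, it
    has a global lift $\phi'$.  After a twist by a $C$-valued
    Dirichlet character, $\phi'$ agrees with the local lifts on the
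    inertia groups at all finite primes.  We make $\phi'$ surjective
    by twisting, for each $j$, by a $\langle c_j \rangle$-valued
    character whose conductor is a new prime, chosen outside $\Sigma$
    and split in the field cut out by $\phi$ and $\mu_{p^N}$.  The
    result is {\em almost good}, in the following sense.  It is
    surjective and unramified outside a finite set $S$ of primes
    $q \equiv 1 \bmod p^N$ not in $\Sigma$, and there are
    $\alpha_v \in C$ such that
    $$
        \phi'(\tau_q) \in \mc{I}', \qquad
        \phi'(\sigma_q) \in \alpha_q\langle \phi'(\tau_q) \rangle
    $$
    for $q \in S$, while the Frobenius at $p$ and complex conjugation
    map to $\alpha_p$ and $\alpha_{\infty}$.

    Given an almost good $\phi'$, we seek new primes
    $q_1,\dots,q_l \notin \Sigma$ in turn, with $\F_p$-valued
    characters $\chi_j$ of conductor $q_j$.  We ask that $q_j$ split
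    completely in the field $E_j$ cut out by $\phi'$, $\mu_{p^N}$, and
    $\chi_1,\dots,\chi_{j-1}$, that $\chi_j(q_i) = 0$ for $i < j$, and
    that $-\chi_j(v)$ be the $j$th coordinate of $\alpha_v$ for
    $v \in S \cup \{p\}$.  If this can be done and
    $\alpha_{\infty} = 0$, then the twist of $\phi'$ by
    $\sum_j \chi_jc_j$ is good.  By Kummer theory and the
    \v{C}ebotarev density theorem, $q_j$ exists provided that the
    values prescribed for $\chi_j$ sum to zero on each product of
    these primes that is a $p$th power in $E_j$.

    If $p$ is odd, then $\alpha_{\infty} = 0$, and a rational number
    that is a $p$th power in the nilpotent extension $E_j$ is one in
    $\Q$.  So the step always succeeds, and the proposition follows by
    induction along the groups $G/G^{p^n}$.

    Now let $p = 2$.  The quadratic subfields of $E_j$ are generated
    by products of $\sqrt{-1}$, $\sqrt{2}$, the $\sqrt{q_i}$, and the
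    square roots of the numbers
    $\prod_{q \in S} q^{\lambda(\phi'(\tau_q))}$ for
    $\lambda \in \Hom(P',\F_2)$.  With $V$ the Frattini quotient of
    $P'$, the step therefore succeeds if
    $$
        o(\phi') = \Bigl(\alpha_2,\ \alpha_{\infty},\
        \sum_{q \in S} \phi'(\tau_q) \otimes \alpha_q\Bigr)
        \in C \oplus C \oplus (V \otimes C)
    $$
    vanishes.

    The coefficients of the Campbell--Hausdorff series in degree $m$
    have $2$-adic valuation at least $1-m$ \cite[II, \S 8.1]{Bo}, and
    $[\mf{L},\mf{L}] \subset 4\mf{L}$.  Hence the part of degree $m$
    of the group law on $\mf{L}$ is $2^{m-1}$ times a polynomial map
    with coefficients in $\Z_2$.  Let $\mc{R}_{n,b}$ be the additive
    group of polynomials in $(\Z/2^n\Z)[t_1,\dots,t_b]$ that have no
    constant term and whose part of each degree $m \ge 1$ is divisible
    by $2^{m-1}$.  It follows that the same law makes
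    $$
        P_{n,b} = \mc{R}_{n,b} \otimes_{\Z_2} \mf{L}
    $$
    a finite group of exponent dividing $2^n$.  The kernel of
    $P_{n+1,b} \to P_{n,b}$ is central and elementary abelian, with
    basis the $2^nfX_i$ for monomials $f$ of degree between $1$ and
    $n+1$.  In particular, the elements $fX_i$ with
    $f \in \mc{R}_{n,b}$ generate $P_{n,b}$, and we let $\mc{I}$
    consist of their conjugates.  We show by induction on $n \le N$
    that there is a good surjection onto $P_{n,b}$ for every $b$.
    Taking $b = 1$ and setting $t_1 = 1$ will then finish the proof.

    The case $n = 0$ is trivial.  Given the result for $n < N$ and an
    integer $B$, we obtain an almost good surjection $\phi'$ onto
    $P_{n+1,Bb}$, whose variables we write as $t_{ij}$ with $i \le B$
    and $j \le b$.  For nonzero $\epsilon \in \{0,1\}^B$, the
    substitution $t_{ij} \mapsto \epsilon_it_j$ defines a surjection
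    $\pi_{\epsilon}$ onto $P_{n+1,b}$.  The composite
    $\pi_{\epsilon}\phi'$ is almost good, with obstruction
    $\pi_{\epsilon}(o(\phi'))$.  Both $C$ and $V$ are spanned by
    elements $fX_i$ in which $f$ is a multiple of a monomial of degree
    between $1$ and $n+1$.  So the coordinates of
    $\pi_{\epsilon}(o(\phi'))$ are polynomials in $\epsilon$ over
    $\F_2$, of degree at most $2n+2$ and without constant term.  Their
    number does not depend on $B$.  For large $B$, the
    Chevalley--Warning theorem provides a common zero
    $\epsilon \neq 0$, and $\pi_{\epsilon}\phi'$ then has a good
    twist.
\end{proof}

\section{Examples and Remarks} \label{examples}

We end with two applications of Theorem \ref{real} and some comments
on the scope of Theorem \ref{general}.

\begin{example} \label{even}
    Let $\GG$ be a simply connected, almost simple Chevalley group,
    and let $G$ be the kernel of $\GG(\OO) \to \GG(\OO/p^m\OO)$, with
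    $p^m > 2$.  This group is uniform, and $\log G = p^m\g(\OO)$.  In
    terms of a Chevalley basis, $\g(\OO)$ is spanned by the
    $\OO$-multiples of the nilpotent elements $X_{\beta}$ and
    $H_{\beta}+X_{\beta}-X_{-\beta}$.  So $G$ is the Galois group of a
    totally real, finitely ramified extension of $\Q$.

    For $\GG = \SL_r$ and $\OO = \zp$, twist the resulting
    representation by a faithful character of $\Gal(\Q_{\infty}/\Q)$.
    We obtain a finitely ramified representation
    $\mc{G}_{\Q} \to \GL_r(\zp)$ that has open image and is trivial on
    complex conjugation.
\end{example}

\begin{example}
    Let $p$ be odd, and let $L$ be as in Theorem \ref{real}(ii).  Then
    $L(\mu_{p^{\infty}})$ is a CM-field with Galois group $G$ over
    $\Q(\mu_{p^{\infty}})$, and the latter field has trivial
    $\mu$-invariant \cite{FW}.  By a theorem of Y.\ Hachimori and R.\
    Sharifi \cite[Theorem 1.2]{HS}, the minus part of the unramified
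    Iwasawa module of $L(\mu_{p^{\infty}})$ has $\zp[[G]]$-rank
    $\lambda^- - 1 + t$.  Here $\lambda^-$ is the minus
    $\lambda$-invariant of $\Q(\mu_p)$, and $t$ counts the primes of
    $\Q(\mu_{p^{\infty}})^+$ above the $q \equiv 1 \bmod p$ that
    ramify in $L$.  Their inertia groups generate $G/G^p$, so
    $t \ge \dim G \ge 3$.  Thus each of the groups $G \times \zp$
    carries, unconditionally, an unramified Iwasawa module that is not
    pseudo-null.
\end{example}

\begin{remark}
    Theorem \ref{general} also produces geometric lifts.  Suppose that
    $F$ is totally real and $G \subset \GG(\OO)$, and let $\delta$ be
    the number of positive roots.  For $v \mid p$, the crystalline
    homomorphisms with fixed regular Hodge--Tate cocharacters form a
    local condition of dimension $d+\delta[F_v:\qp]$, as crystalline
    lifting rings have regular generic fibers of that dimension
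    \cite[\S 3.3]{BG}.  If the lifts at the real places are odd, in
    that $\dim \g^{D_v} = \delta$, then the sum in Theorem
    \ref{general} is zero.  So $\bar{\rho} \bmod G_{n-c}$ has a
    finitely ramified crystalline lift whenever $\bar{\rho}$ has such
    lifts locally.
\end{remark}

\begin{remark}
    The proofs give no bound on the number of auxiliary primes.  They
    also use the openness of the image throughout, by way of Lemma
    \ref{const}.  We do not know whether every $p$-adic Galois
    representation, regardless of its image, is a limit of finitely
    ramified ones with the same coefficients.
\end{remark}

\end{document}
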